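\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,geometry,hyperref}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmIntro}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
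\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\be}{\mathbf e}
\newcommand{\rbar}{\overline r}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\bbra}[1]{\llbracket #1\rrbracket}

\title{Asymptotic growth of mod $p$ cohomology for $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the smooth mod $p$ representation $\pi$ cut out by an absolutely irreducible Galois representation in the cohomology of a tower of Shimura curves or Shimura sets, at a place above $p$ of degree $d$. For $p$ odd, $\pi$ is known to have Gelfand--Kirillov dimension $d$. This means that the dimension of its invariants under the $n$-th principal congruence subgroup lies between two positive multiples of $p^{nd}$. We show that this dimension is asymptotic to $c\,p^{nd}$ for a constant $c>0$. We make no assumption on the prime, the local field, the local Galois representation or the tame level. The proof locates the support of $\pi$ in a nilpotent cone on the Fargues--Fontaine curve.
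\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Growth of invariants in mod $p$ cohomology}

Let $D$ be a quaternion division algebra over a totally real field $F$, split at at most one infinite place. Let $v$ be a place above a prime $p$ and put $d=[F_v:\Qp]$. Choose a compact open subgroup $V^v$ of $(D\otimes_F\mathbb A_F^{\infty,v})^\times$, a finite field $\F$ of characteristic $p$, and an absolutely irreducible continuous $\rbar:G_F\to\GL_2(\F)$. When $D$ is indefinite, with Shimura curves $X_V$, we study the representation
\begin{equation}\label{eq:pi}
\pi=\varinjlim_{V_v}\Hom_{G_F}\big(\rbar,H^1_{\text{\'et}}(X_{V^vV_v,\overline F},\F)\big)
\end{equation}
of $D_v^\times$. When $D$ is definite, $\pi$ denotes the Hecke eigenspace of $\rbar$ in the smooth $\F$-valued functions on $D^\times\backslash(D\otimes_F\mathbb A_F^\infty)^\times/V^v$. We assume $\pi\ne0$. Let $K_n=1+p^n\cO_{D_v}$, where $\cO_{D_v}$ is a maximal order.

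The main theorem of Breuil, Herzig, Hu, Morra and Schraen \cite[Thm.~1.1]{BHHMS} says that $\pi$ has Gelfand--Kirillov dimension $d$. Equivalently, there are constants $a,b$ with
\begin{equation}\label{eq:GK}
0<a\le p^{-nd}\dim_\F\pi^{K_n}\le b\qquad(n\ge1).
\end{equation}
They assume that $F$ and $D$ are unramified above $p$ and that $\rbar$ is semisimple and very generic at $v$. They also impose the Taylor--Wiles condition and restrictions at the other places. Semisimplicity was removed by Hu--Wang \cite{HW} and Wang \cite{Wa}, and Dotto--Le Hung \cite{DL} allowed $D_v$ to be a division algebra. Sorgdrager \cite{So1,So2} found a different proof of the upper bound, based on the Casimir operator, which works for ramified $F_v$. With the lower bound of Zhao \cite{Zh} it gives \eqref{eq:GK} for $p>2$ without genericity assumptions; see the account in \cite[\S1]{DLLM}.

These results give the order of magnitude of $\dim\pi^{K_n}$ and leave room for the ratio in \eqref{eq:GK} to oscillate. For complex representations of finite length, the local character expansion excludes oscillation. For mod $p$ representations of $\GL_2(\Qp)$ there are the explicit formulas of Morra \cite{Mor}, which rest on the classification of irreducible representations. Neither tool is available for $\pi$ when $d>1$.

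\subsection{The main theorem and a local version}

\begin{thmIntro}[Theorem \ref{thm:global}]\label{thm:A}
There is a real number $c(\pi)>0$ such that
\[\dim_\F\pi^{K_n}=\big(c(\pi)+o(1)\big)\,p^{nd}\qquad(n\to\infty).\]
The same holds, with another constant, for the groups $1+p^n\mathfrak L$, where $\mathfrak L$ is any $\Zp$-lattice in $D_v$. The limit also exists for every subquotient of $\pi$, and it is additive in short exact sequences of subquotients.
\end{thmIntro}

There is no hypothesis beyond those of the first paragraph. In particular $p=2$ is allowed, a case in which \eqref{eq:GK} itself is not covered by the works above. As far as we know, the existence of the limit is new for every $d>1$, even under the hypotheses of \cite{BHHMS}. We do not compute $c(\pi)$ and we do not obtain a rate of convergence.

Theorem \ref{thm:A} is deduced from a local statement. Let $\fg$ be the Lie algebra of trace zero elements of $D_v$, and let $G$ be a small open subgroup of the norm one group. In \S\ref{sec:support} we define what it means for an $\Fp\bbra G$-module to have \emph{nilpotent support}.

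\begin{thmIntro}[Theorem \ref{thm:local} and Corollary \ref{cor:banach}]\label{thm:B}
Let $M$ be a finitely generated $\Fp\bbra G$-module with nilpotent support and let $\fl\subset\fg$ be a $\Zp$-lattice. Then the normalized dimensions of coinvariants $p^{-nd}\dim M_{\exp(p^n\fl)}$ converge, and the limit is additive in $M$. This applies to the dual of the reduction of any admissible Banach representation of $G$ with an infinitesimal character.
\end{thmIntro}

Over a commutative power series ring, the analogous limit is the Hilbert--Kunz multiplicity, which exists by a theorem of Monsky \cite{Mon}. He compares a module with its restriction along Frobenius, by means of a map with small cokernel. The ring $\Fp\bbra G$ has no Frobenius endomorphism, and most of our work goes into replacing that map.

\subsection{The proof}

\subsubsection{The support}
The elements $\exp(p^nX)$, $X\in\fg$, commute more and more accurately as $n$ grows. In the limit they have a joint spectrum on $M$, which is a set of characters $\chi$ of $\fg$ with values in valued fields of characteristic $p$. Through $\log[\chi(\cdot)]$, such a character is a section of $\fg^*\otimes\cO(1)$ on the Fargues--Fontaine curve. We show that for $M=\pi^\vee$ all these sections are nilpotent (\S\ref{sec:support}, \S\ref{sec:sen} and \S\ref{sec:global}).

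The idea of using the Casimir operator in distribution algebras of radius close to $1$ to get information mod $p$ is due to Sorgdrager \cite{So1}, and its extension to Hecke families is in \cite{So2}. He works with principal symbols, while we need the relation to all orders. The identification of the Casimir operator in terms of the Sen polynomial is due to Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}. Nilpotence implies that $M$ is finite over the Iwasawa algebra of a compact torus $T$. Finiteness of this kind was proved by Zhao \cite{Zh}, for a ramified torus and $p>2$.

\subsubsection{The discriminant}
Restricting $\chi$ to the Lie algebra of $T$ gives one section $t$ of a line bundle of degree $d$. Where $t$ has simple zeros, the nilpotent cone modulo the torus behaves like a finite unramified cover. In \S\ref{sec:disc} we construct functions of very small order which are very small wherever $t$ has a multiple zero. They serve as a discriminant for this cover.

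\subsubsection{Comparing two levels}
From such a function we obtain an approximate separability idempotent for the cover. It turns a $T$-linear map into a map that intertwines the operators of level $n$ with those of level $n'$, after a Frobenius twist on $T$. A generic choice has small cokernel, and this shows that the normalized dimensions form a Cauchy sequence (\S\ref{sec:conv}).

\subsection{Notation}

Let $L/\Qp$ have degree $d$, ramification index $e$, uniformizer $\varpi$ and residue field $\F_q$. Let $E$ be its unramified quadratic extension, with residue field $k\subset\Fpbar$ and norm one group $E^1$. Let $\mathsf D$ be a quaternion algebra over $L$, possibly split. Write
\[\mathsf D=E\oplus E\bj,\qquad E=L(\bi),\qquad \bi^2=\mathsf a,\quad\bj^2=\mathsf b,\quad\bi\bj=-\bj\bi\]
with $\mathsf a,\mathsf b\in L^\times$. Put $\ft=L\bi$, $\fp=E\bj$ and $\fg=\ft\oplus\fp$.

Fix an $\cO_L$-lattice $\ft_0\subset\ft$ and an $\cO_E$-lattice $\fp_0\subset\fp$, and put $\fg_0=\ft_0\oplus\fp_0$. After scaling by a power of $p$, we have $[\fg_0,\fg_0]\subset p^2\fg_0$, and $G=\exp(\fg_0)$ is a uniform group which injects into $\mathsf D^\times/L^\times$. Put $G_n=\exp(p^n\fg_0)$, $T_n=\exp(p^n\ft_0)$ and $T=T_0$. Let $\fm$ and $\fn$ be the maximal ideals of $\Lambda=\Fp\bbra G$ and of $\Fp\bbra T=\Fp\bbra{y_1,\dots,y_d}$. The $\fm$-adic graded ring of $\Lambda$ is a polynomial ring in $3d$ variables, and (see \cite{DDMS})
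\begin{equation}\label{eq:unif}
[G_m,G_n]\subset G_{m+n},\qquad \exp:p^n\fg_0/p^{2n}\fg_0\xrightarrow{\sim}G_n/G_{2n},\qquad G_n\subset1+\fm^{p^n}.
\end{equation}

The letter $C$ denotes an algebraically closed field over $\Fpbar$, complete for a nontrivial real valuation $\val$. The valuation of a matrix is the minimum of the valuations of its entries.

\section{Preliminaries}

This section collects what we need about perfect rings and about the curve, and describes the nilpotent cone.

\subsection{Perfect filtered rings}

A \emph{filtration} on a commutative ring $A$ is a map $\omega:A\to\mathbb R\cup\{\infty\}$ with $\omega(0)=\infty$, $\omega(1)\ge0$ and
\[\omega(f-f')\ge\min(\omega(f),\omega(f')),\qquad\omega(ff')\ge\omega(f)+\omega(f').\]
We call $(A,\omega)$ \emph{perfect} if $A$ is a perfect $\Fp$-algebra and $\omega(f^p)=p\,\omega(f)$. A quotient is filtered by the supremum over all lifts. A tensor product is filtered by the supremum of $\min_i(\omega(f_i)+\omega(f_i'))$ over all expressions $\sum f_i\otimes f'_i$. Quotients of perfect filtered rings by radical ideals, and their tensor products over perfect rings, are again perfect, since Frobenius is bijective on lifts and on expressions.

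A \emph{point} of $A$ is a homomorphism $\chi:A\to C$, for some $C$, with $\val\circ\chi\ge\omega$. The functions $\val\circ\chi$ form the Berkovich spectrum $\cM(A)$, a compact Hausdorff space. For perfect $(A,\omega)$, the spectral radius formula and Shilov's idempotent theorem \cite[Thms.~1.3.1, 7.4.1]{Ber} give:
\begin{enumerate}[(B1)]
\item $\omega(f)=\inf_\chi\val\chi(f)$ for all $f\in A$;
\item if $U\subset\cM(A)$ is open and closed and $N>0$, there is $h\in A$ with $\val(h-1_U)\ge N$ at every point.
\end{enumerate}

\subsection{Period rings}

Write $W_L(S)$ for the $\cO_L$-Witt vectors of a perfect $\F_q$-algebra $S$. Let $B$ be the Fargues--Fontaine ring of $C$ and $L$, with its Gauss valuations $\val_r(\sum[a_i]\varpi^i)=\min_i(\val a_i+ir)$, $r>0$, and its $q$-Frobenius $\varphi$. It contains $E$. We use the following facts from \cite[Chs.~2, 4, 6]{FF}.
\begin{enumerate}[(F1)]
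\item For $0\ne\zeta\in\fm_C$, the quotient $\theta_\zeta:B\to B/(\varpi-[\zeta])$ is a valued field, normalized by $\val\theta_\zeta[a]=\val a$. We have $\val\theta_\zeta f\ge\val_{\val\zeta}f$. The function $\delta(\zeta,\zeta')=\val\theta_\zeta(\varpi-[\zeta'])$ is symmetric and satisfies $\delta(\zeta,\zeta'')\ge\min(\delta(\zeta,\zeta'),\delta(\zeta',\zeta''))$. The \emph{zeros} of $f$ are the ideals $(\varpi-[\zeta])$ containing it.
\item For $f\ne0$ and a compact interval $I$, we can write $f=f_*\prod_i(\varpi-[\zeta_i])$, a finite product with $\val\zeta_i\in I$, such that $\val\theta_\zeta f_*=\val_{\val\zeta}f_*$ whenever $\val\zeta\in I$. The function $r\mapsto\val_rf$ is piecewise affine, and its slope drops at $r$ by the number of zeros of valuation $r$. Elements with the same divisor differ by a unit.
\item Up to a unit of $W_L(\Fpbar)$, the nonzero elements of $B^{\varphi=q}$ are the products of $d$ nonzero elements of the infinite dimensional space $B^{\varphi=\varpi}$. Taking divisors identifies the $L$-lines in $B^{\varphi=\varpi}$ with the $\varphi$-orbits of points, each with multiplicity one. The same holds for $(E,\varphi^2,q^2,2d)$, and $B^{\varphi^2=1}=E$.
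\item The map $\log[\,\cdot\,]$ induces topological isomorphisms $L\otimes_{\Qp}(1+\fm_C)\cong B^{\varphi=q}$ and $E\otimes_{\Qp}(1+\fm_C)\cong B^{\varphi^2=q^2}$. For the Artin--Hasse series, $\log[\mathrm{AH}(y)]=\sum_{n\in\Z}p^{-n}[y^{p^n}]$.
\end{enumerate}

The next statement is the approximation lemma of Kedlaya--Liu and Scholze \cite{KL,Sch}. We recall the proof because uniformity in the point matters to us.

\begin{lem}\label{lem:approx}
Let $f\in W_L(S)[1/p]$ and $N\ge0$. There is $\tau\in S[z^{\pm1/p^\infty}]$ such that, for every $\F_q$-homomorphism $S\to\cO_C$ and every $0\neq\zeta\in\fm_C$,
\[\min(\val\theta_\zeta f,\,N\val\zeta)=\min(\val\tau(\zeta),\,N\val\zeta).\]
\end{lem}
\begin{proof}
We may assume $f\in W_L(S)$ and $N\in\Z$. In $W_L(S[z^{1/p^\infty}])$ put $f_0=f$, write $f_i=[\tau_i]+\varpi f_i'$, and put $f_{i+1}=[\tau_i]+[z]f_i'$. After specialization all $f_i$ have the same image under $\theta_\zeta$. Let $r=\val\zeta$ and let $\gamma_i$ be the infimum of the valuations of the Teichm\"uller coefficients of $f_i$. Then $\val\theta_\zeta(f-[\tau_i])\ge\gamma_i+r$, so
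\[\gamma_{i+1}\ge\min(\val\tau_i(\zeta),\gamma_i+r)=\min(\val\theta_\zeta f,\gamma_i+r).\]
Hence $\gamma_N\ge\min(\val\theta_\zeta f,Nr)$, and $\tau=\tau_N$ works.
\end{proof}

We will detect multiple zeros by finite differences. Let $\mathbb M$ be the infinite set of integers $m\ge2$ with $(m-1)(p-1)/e\notin p^{\Z}$.

\begin{lem}\label{lem:delta}
For $m\in\mathbb M$ we have $\delta(\zeta,\zeta+\zeta^m)=\delta_m\val\zeta$, where $\delta_m\in\Z[1/p]$ does not depend on $C$ or $\zeta$, and $\delta_m\to\infty$.
\end{lem}
\begin{proof}
The left side is $\val\zeta+\val\theta_\zeta([1+\zeta^{m-1}]-1)$. By Lemma \ref{lem:approx} it is $\delta_m\val\zeta$ for a constant $\delta_m\in\Z[1/p]\cup\{\infty\}$, and $\delta_m\to\infty$ by continuity of $[\,\cdot\,]$. If $\delta_m=\infty$, then for large $j$ the element $\eta=\theta_\zeta[1+\zeta^{(m-1)/p^j}]$ is a $p$-power root of unity with $\val(\eta-1)=(m-1)p^{-j}\val\zeta$. Since $\val p=e\val\zeta$, this contradicts $m\in\mathbb M$.
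\end{proof}

\subsection{Nilpotent characters}

Let $(e_i)$, $(e_i^*)$ be trace-dual $\Qp$-bases of $L$, and put $\iota(X)=\sum_ie_iX\otimes e_i^*\in\fg\otimes_{\Qp}L$. The Casimir element is
\[\Omega=\mathsf a^{-1}\iota(\bi)^2+\mathsf b^{-1}\iota(\bj)^2-(\mathsf{ab})^{-1}\iota(\bi\bj)^2\in U(\fg)\otimes_{\Qp}L .\]
An embedding $L\to\Qpbar$ sends it to the Casimir element of the corresponding factor $\mathfrak{sl}_2$ of $\fg\otimes\Qpbar$, which acts on $\mathrm{Sym}^n$ by $n(n+2)$. The \emph{components} of $\Omega$ are its coefficients in $U(\fg)$ with respect to the basis $(e_i)$.

Let $\chi:\fg\to1+\fm_C$ be a continuous character. By (F4) it is equivalent to the $L$-linear map $\phi:\fg\to B^{\varphi=q}$, $\phi(X)=\sum_ie_i^*\log[\chi(e_iX)]$. Write
\[\phi(\bi)=t,\qquad\phi(u\bj)=uw+\overline u\,\overline w\quad(u\in E).\]
Then $t\in B^{\varphi=q}$ is equivalent to $\chi|_\ft$, the element $w\in B^{\varphi^2=q^2}$ is equivalent to $\chi|_\fp$, and $\overline w=q^{-1}\varphi(w)$. The group $E^1$ acts on characters through multiplication on $\fp$, and $u$ sends $(t,w)$ to $(t,uw)$. Substituting $\log[\chi(X)]$ for each $X$ in $\Omega$ gives
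\[\Omega(\chi)=t^2/\mathsf a+4w\overline w/\mathsf b\in B.\]
We say that $\chi$ is \emph{nilpotent} if $\Omega(\chi)=0$.

\begin{lem}\label{lem:fibres}
Consider the nilpotent characters with a given $t$.
\begin{enumerate}[(i)]
\item If $t=0$, only the trivial character occurs.
\item If $t\ne0$, they form finitely many free $E^1$-orbits, and no new ones appear when $C$ is enlarged.
\item If $t\ne0$ has only simple zeros, two of them lie in different orbits if and only if $w\overline w'$ has a zero of order at least $3$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) holds because $B$ is a domain. In (ii), the divisor of $w$ is $\varphi^2$-invariant and bounded by twice that of $t$, which leaves finitely many possibilities. By (F3) each is the divisor of an element of $B^{\varphi^2=q^2}$ defined over $C$, unique up to $E^\times$ even over larger fields. Fixing $w\overline w$ reduces $E^\times$ to $E^1$.

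In (iii), if $w'\in E^1w$ then $w\overline w'\in E^\times t^2$. Otherwise the divisors of $w$ and $w'$ differ. They have the same degree modulo $\varphi^2$, so at some zero the order of $w$ exceeds that of $w'$. There $w'\overline w'$ has order $2$, so $w\overline w'$ has order at least $3$.
\end{proof}

\section{The support of an Iwasawa module}\label{sec:support}

We define the support and prove a criterion for its nilpotence. All $\Lambda$-modules denoted by $M$ are finitely generated.

\subsection{Definition}

Let $A=\Fp[\fg]$ be the group algebra of the abstract additive group $\fg$, with basis $\ang X$. It is a perfect ring. For $f=\sum c_X\ang X$ in $A$ or in $\Qp[\fg]$, put $f_n=\sum c_X\exp(p^nX)$, which is defined for large $n$. By \eqref{eq:unif}, for $f,f'\in A$,
\begin{equation}\label{eq:transport}
(f^p)_n=f_{n+1},\qquad(ff')_n\equiv f_nf'_n\pmod{\fm^{p^{2n-O(1)}}}.
\end{equation}
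The \emph{gain} of an operator on a filtered module is the supremum of the $a$ such that it maps $\mathrm{Fil}^s$ into $\mathrm{Fil}^{s+a}$ for all $s$. Give $M$ the $\fm$-adic filtration and put
\[\omega_M(f)=\liminf_np^{-n}\gain_M(f_n).\]
By \eqref{eq:transport}, $(A,\omega_M)$ is a perfect filtered ring. We have $\omega_M\ge0$, and $\omega_M(\ang X-1)\ge p^j$ for $X\in p^j\fg_0$, $j\in\Z$. So its points are continuous characters $\fg\to1+\fm_C$.

\begin{definit}
The module $M$ has \emph{nilpotent support} if every point of $(A,\omega_M)$ is nilpotent.
\end{definit}

If $M'$ is a quotient of $M$ then $\omega_{M'}\ge\omega_M$. By the Artin--Rees property the same is true for submodules. So nilpotent support passes to subquotients.

\subsection{Restriction to the torus}

The following should be compared with \cite[Thm.~1.1]{Zh}.

\begin{prop}\label{prop:torus}
If $M$ has nilpotent support, there is an integer $\kappa\ge1$ with $\fm^{\kappa s}M\subset\fn^sM$ for all $s\ge1$. In particular $M$ is finitely generated over $\Fp\bbra T$.
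\end{prop}
\begin{proof}
Let $J$ be the kernel of $A\to\Fp[\fg/\ft]$. By Lemma \ref{lem:fibres}(i), $A/J$ has no point other than the trivial character. By (B1), for $X$ in a basis of $\fg_0$ the element $\ang X-1$ is congruent modulo $J$ to an element with $\omega_M>2$. Fix a large $Q=p^n$. Then \eqref{eq:transport} gives
\[(\exp X-1)^Q\,\fm^sM\subset\fn\,\fm^sM+\fm^{s+2Q}M\qquad(s\ge0).\]
For $s\ge3dQ$ we have $\fm^{s+Q}=\sum_X(\exp X-1)^Q\fm^s$, as one sees in the graded ring. Hence $\fm^{s+Q}M\subset\fn\fm^sM+\fm^{s+2Q}M$. Since $\fn\fm^sM$ is closed, iteration gives $\fm^{s+Q}M\subset\fn\fm^sM$. Take $\kappa=(3d+1)Q$.
\end{proof}

We write $\rk M$ for the generic rank of $M$ over $\Fp\bbra T$.

\subsection{A criterion for nilpotence}\label{sec:criterion}

Let $P$ be a finitely generated $p$-torsion free module over $S=\Zp\bbra{x_1,\dots,x_r}\bbra G$, and let $\overline P=P/pP$. Write elements of $S$ as ordered power series in the $x_i$ and the $\exp X-1$, for $X$ in a basis of $\fg_0$. Give weight $\lambda\ge2$ to $p$, weight $\ell\ge1$ to the $x_i$ and weight $1$ to the $\exp X-1$. This is a ring filtration by \cite[\S4]{ST}. It induces filtrations $\wt_\lambda$ on $P$ and $\overline{\wt}$ on $\overline P$. The latter is independent of $\lambda$. We write $\gain_\lambda$ and $\overline{\gain}$ accordingly. Part (i) of the next lemma is a version of the torsion freeness theorem of \cite{So1}.

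\begin{lem}\label{lem:lift}
Fix $\ell$. There is $\lambda_0$ such that for $\lambda\ge\lambda_0$:
\begin{enumerate}[(i)]
\item $\wt_\lambda(py)=\lambda+\wt_\lambda(y)$ for $y\in P$;
\item $\min(\overline{\gain}(u),\lambda-\lambda_0)\le\gain_\lambda(u)\le\overline{\gain}(u)$ for $u\in\Zp\bbra G$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $P=S^h/K$. Choose finitely many $k_i\in K$ whose reductions have symbols generating the graded module of the image $\overline K\subset(S/p)^h$. Let $\lambda_0\ge2$ bound the weights of these reductions. For $\lambda\ge\lambda_0$, every element of $\overline K$ then has a lift to $K$ of the same weight. Suppose $py$ is represented by $y_1\in S^h$ of weight $\ge s$. Subtracting such a lift of $\overline y_1$, we may assume $y_1=py_2$. Then $y_2$ represents $y$ and has weight $\ge s-\lambda$. This proves (i).

An element of $\overline P$ of weight $\ge s$ has a lift whose weight is $\ge s$ for all $\lambda$ at once. This gives the second inequality of (ii). It suffices to test the first on the image $y$ of a monomial of $S^h$ with coefficient $1$ and weight $s$. Let $0\le a\le\overline{\gain}(u)$. Then $uy=y'+py''$, with $y'$ of weight $\ge s+a$ for all $\lambda$. By (i), $\wt_\lambda(y'')\ge\wt_{\lambda_0}(y'')\ge s-\lambda_0$. So $\wt_\lambda(uy)\ge s+\min(a,\lambda-\lambda_0)$.
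\end{proof}

By (i) the filtration extends to $P[1/p]$. Let $P_{\lambda,\ell}$ be the completion. The distribution algebra $D(G)$, and hence $U(\fg)$, acts on it.

\begin{prop}\label{prop:criterion}
Suppose there is a constant $c$ such that, for every $j\ge0$ and all large $n$, the components of $\Omega$ have gain at least $-(2(n-j)+c)p^n$ on $P_{p^n,p^j}$. Then $M=P/(p,x_1,\dots,x_r)P$ has nilpotent support.
\end{prop}
\begin{proof}
Let $\chi$ be a point of $(A,\omega_M)$. Fix $j$ and take $\ell=p^j$. Put
\[\overline\omega(f)=\liminf p^{-n}\,\overline{\gain}(f_n)\quad(f\in A),\qquad\widetilde\omega(f)=\liminf p^{-n}\gain_{p^n}(f_n)\quad(f\in\Qp[\fg]).\]
We have $\overline\omega\le\omega_M$ and $\overline\omega(f^p)=p\,\overline\omega(f)$. For $\gamma\in G_i$ with $i\ge n$, the binomial formula shows that $\gamma-1$ has weight $\ge(i-n+1)p^n$ when $\lambda=p^n$. So $\widetilde\omega$ is a filtration by \eqref{eq:unif}. Lemma \ref{lem:lift} gives $\widetilde\omega(pf)=1+\widetilde\omega(f)$ and
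\begin{equation}\label{eq:sandwich}
\min(1,\overline\omega(\overline f))\le\widetilde\omega(f)\le\overline\omega(\overline f)\qquad(f\in\Zp[\fg]).
\end{equation}
Let $[\chi]:\Qp[\fg]\to B$ send $\ang X$ to $[\chi(X)]$, and put $\omega_\chi=\val_{1/e}\circ[\chi]$, so that $\omega_\chi(p)=1$.

\emph{Step 1. We have $\omega_\chi\ge\widetilde\omega$.} We prove $\omega_\chi(f)\ge\min(\widetilde\omega(f),N)$ for $f\in\Zp[\fg]$ by induction on $N$, the case $N=0$ being clear. Put $a=\min(\widetilde\omega(f),N)$. Choose a power $Q\ge N$ of $p$ and a lift $h\in\Zp[\fg]$ of $\overline f^{1/Q}$. Then $\val\chi(\overline h)\ge\overline\omega(\overline h)\ge a/Q$, and $a/Q\le1$. So $\omega_\chi(h)\ge a/Q$, and $\widetilde\omega(h)\ge a/Q$ by \eqref{eq:sandwich}. Write $f=h^Q+pf'$. Then $\widetilde\omega(f')\ge a-1$, so $\omega_\chi(f')\ge a-1$ by induction. Hence $\omega_\chi(f)\ge a$.

\emph{Step 2.} Let $\Omega'=\sum c_{XY}XY$ be a component of $\Omega$, with $X,Y\in\fg_0$. Let $\log_K$ be the logarithm series truncated in degree $K$, and put $f^{(K)}=\sum c_{XY}\log_K\ang X\log_K\ang Y$. For $\lambda=p^n$, the element $\exp(p^nX)-1$ has weight $\ge p^n$. So $\log_K\exp(p^nX)-p^nX$ has weight at least $p^n\inf_{i>K}(i-\log_pi)$. By hypothesis $p^{2n}\Omega'$ has gain at least $(2j-c)p^n$. It follows that $\widetilde\omega(f^{(K)})\ge2j-c$ for large $K$. Step 1 now gives
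\[\val_{1/e}\Big(\sum c_{XY}\log[\chi(X)]\log[\chi(Y)]\Big)\ge2j-c.\]
As $j$ and $\Omega'$ are arbitrary, $\Omega(\chi)=0$.
\end{proof}

\section{The discriminant locus}\label{sec:disc}

We show that the characters of $\ft$ for which $t$ has a multiple zero form a negligible set, in the sense of Proposition \ref{prop:disc}. No module appears in this section.

\subsection{Statement and charts}

Let $\ord$ be the $\fn$-adic valuation, extended to the perfection of $\Fpbar\bbra T$. The map $\ang X\mapsto\exp(p^nX)^{1/p^n}$ identifies $\Fp[\ft]$ with a dense subring of the perfection of $\Fp\bbra T$. For a continuous character $\chi:\ft\to1+\fm_C$ put $\val\chi=\min_{X\in\ft_0}\val(\chi(X)-1)$. Let $\cD$ be the collection of those $\chi$, over all $C$, for which $t$ is zero or has a multiple zero.

\begin{prop}\label{prop:disc}
For all $\eps,N>0$ there is $g\in\Fp[\ft]$ with $\ord g\le\eps$ such that $\val\chi(g)>N$ for every $\chi\in\cD$ with $\val\chi\ge1$.
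\end{prop}

We first choose coordinates. Identify $\ft_0$ with the inverse different of $L$, which changes $t$ by a factor in $L^\times$. Let $(\lambda_i)_{0\le i<e}$ be its $W(\F_q)$-basis dual to $(\varpi^i)$. By (F4) the formula
\[\chi([c]\lambda_i)=\prod_{j\bmod d/e}\mathrm{AH}(c^{p^j}Y_{i,j})\qquad(c\in\F_q)\]
defines a character for any $Y_{i,j}\in\fm_C$, because its logarithm extends linearly in $[c]$. The linear part of this substitution is invertible, so $k\bbra T=k\bbra{Y_{i,j}}$. In these coordinates
\begin{equation}\label{eq:t}
t=\sum_{i=0}^{e-1}\sum_{n\in\Z}\varpi^ip^{-n}[Y_{i,-n}^{p^n}],\qquad\val_rt=\min_{i,n}\big((i-en)r+p^n\val Y_{i,-n}\big).
\end{equation}
The second formula holds because the slopes $i-en$ are distinct. Rename the coordinates $Y_1,\dots,Y_d$, and write $\val Y$ for the vector of their valuations.

Call a compact subset $\Theta$ of $\{u\in\mathbb R_{>0}^d:\min u_a=1\}$ \emph{good} if for all $\eps,N>0$ there is $g\in k[Y^{1/p^\infty}]$ with $\ord g\le\eps$ and $\val\chi(g)\ge N$ for all $\chi\in\cD$ with $\val Y\in\Theta$. We will prove:

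\begin{lem}\label{lem:good}
Every point $u^0$ with $\min u^0_a=1$ has a good neighbourhood.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Finite unions of good sets are good, by taking products. So every compact $\Theta$ is good. Rescaling the valuation of $C$, we need only treat $\val\chi=1$ and the trivial character. For a small positive $\eta\in\Z[1/p]$, the function $(Y_1\cdots Y_d)^\eta$ deals with all characters having some $\val Y_a\ge(N+1)/\eta$. The other vectors $\val Y$ lie in a compact set, and we multiply by a function that works for it. Finally we take the product of the $\Gal(k/\Fp)$-conjugates and approximate by an element of $\Fp[\ft]$.
\end{proof}

Fix $u^0$. Choose a positive $\alpha\in\Z[1/p]$ such that, for $\val Y=u^0$ and $r=\alpha u_1^0$, the minimum in \eqref{eq:t} is attained only once. The same term gives the strict minimum at $r=\alpha\val Y_1$ for all $\val Y$ in a small closed simplicial cone with $u^0$ in its interior. We take this cone to be spanned by vectors $m_1,\dots,m_d\in\Z_{>0}^d$, and put
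\[Y_a=\prod_bs_b^{m_{b,a}},\qquad\mu=Y_1^\alpha,\qquad\cR=\bigcup_{Q=p^i}k\bbra{s_1^{1/Q},\dots,s_d^{1/Q}}.\]
A \emph{chart point} is an element $s\in(\fm_C\setminus\{0\})^d$. Chart points give all characters with $\val Y$ in the open cone. A normal noetherian local domain is the intersection of the discrete valuation rings of its fraction field that dominate it. Hence:
\begin{itemize}
\item[$(*)$] an element of $\Frac\cR$ whose valuation is $\ge0$ (resp.\ $>0$) at all chart points with $\cR\to C$ injective lies in $\cR$ (resp.\ in its maximal ideal).
\end{itemize}

At a chart point put $r=\val\mu$. Then $t$ has no zero of valuation $r$ or $qr$, and it has $d$ zeros $\zeta_1,\dots,\zeta_d$ in between, counted with multiplicity. They represent all its zeros modulo $\varphi$. By (F2) and \eqref{eq:t} there is an integer $c_1$, depending only on the chart, such that
\begin{equation}\label{eq:factor}
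\Big|\val\theta_\zeta t-\sum_{i=1}^d\delta(\zeta,\zeta_i)\Big|\le c_1r\qquad(r\le\val\zeta\le qr).
\end{equation}
For fixed $s$, the difference on the left depends only on $\val\zeta$.

By perturbing the factors in (F3) and using (F4), we find a chart point $s^0$ at which the $\zeta_i$ are distinct zeros. Fix $s^0$, and a constant $c_2$ with $\delta(\zeta_i,\zeta_j)\le c_2r$ at $s^0$ for $i\ne j$.

\subsection{An approximate discriminant}

\begin{lem}\label{lem:Gamma}
There is a constant $c_3$ with the following property. For every large $m\in\mathbb M$ there is $\Gamma\in\cR$, of order at most $c_3$ in the variables $s_b$, such that $\val\Gamma\ge\delta_mr$ at all chart points in $\cD$.
\end{lem}
\begin{proof}
\emph{Step 1. Construction.} Take a large $N'>d(\delta_m+1)+c_1$. The series \eqref{eq:t} can be truncated uniformly on the chart. So Lemma \ref{lem:approx} gives $\tau=\sum_j\tau_jz^j$, with $\tau_j\in k[Y^{1/p^\infty}]$, such that at all chart points
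\begin{equation}\label{eq:tau}
\min(\val\tau(\zeta),N'\val\zeta)=\min(\val\theta_\zeta t,N'\val\zeta)\qquad(r/2\le\val\zeta\le2qr).
\end{equation}
For $N'$ large, $\tau$ and $t$ therefore have the same Gauss valuations on this interval. So one fixed term $\tau_{j_0}z^{j_0}$ strictly dominates when $\val z=r$, and $\tau_{j_0-d}z^{j_0-d}$ strictly dominates when $\val z=qr$.

Choose a power $Q$ of $p$ clearing the denominators of $\alpha$, $\delta_m$ and all exponents in $\tau$. By $(*)$, the Laurent polynomial $\tau(\mu z)/(\tau_{j_0}\mu^{j_0})$ has coefficients in $\cR$ and reduces to $z^{j_0}$. The same holds with $\mu^q$ and $j_0-d$. Apply Weierstrass preparation to both and divide. We obtain a monic polynomial in $z^{1/Q}$ over $\cR$, of degree $dQ$, whose roots at each chart point are the zeros $\zeta$ of $\tau$ with $r<\val\zeta<qr$. We call them the \emph{roots} and give each the mass $1/Q$, with multiplicity, so that the total mass is $d$. Put
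\[\zeta'=\zeta+\zeta^m,\qquad u(\zeta)=\zeta^{-\delta_m}\tau(\zeta'),\qquad\Gamma=\mu^{dc_1}\prod_{\text{roots}}u(\zeta)^{1/Q}.\]
Using resultants, $\Gamma$ is an element of $\Frac\cR$ whose denominator vanishes at no chart point.

\emph{Step 2. Integrality and order.} Let $\zeta$ be a root. By \eqref{eq:factor} and \eqref{eq:tau} there is $i$ with $\delta(\zeta,\zeta_i)>\delta_m\val\zeta$. By Lemma \ref{lem:delta}, $\delta(\zeta',\zeta_i)=\delta_m\val\zeta$. Hence $\val u(\zeta)\ge-c_1r$. So $\val\Gamma\ge0$ at all chart points, and $\Gamma\in\cR$ by $(*)$.

At $s^0$, once $\delta_m>c_2$, we also have $\delta(\zeta',\zeta_j)\le c_2r$ for $j\ne i$. So $\val u(\zeta)\le(dc_2+c_1)r$. Thus $\val\Gamma(s^0)$ is bounded independently of $m$, and so is the order of $\Gamma$.

\emph{Step 3. Multiple zeros.} Suppose $\zeta_1$ is a multiple zero, and put $r_1=\val\zeta_1$. Choose $\nu$ in the value group with $\delta_mr_1<\nu<(\delta_m+1)r_1$, different from all $\delta(\zeta_1,\zeta_i)$. Let $l\ge2$ be the number of $i$ with $\delta(\zeta_1,\zeta_i)>\nu$. We claim that the roots in
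\[W=\{\zeta:\val\zeta=r_1,\ \delta(\zeta,\zeta_1)\ge\nu\}\]
have mass $l$.

Let $\sigma$ be given by Lemma \ref{lem:approx} for $\varpi-[\zeta_1]$ and $N'$. Its Gauss valuation at $r'\in[r,qr]$ is $\min(r',r_1)$. So its zeros of valuation $r_1$ have mass $1$, in the same normalization, and $W=\{\val\zeta=r_1,\ \val\sigma(\zeta)\ge\nu\}$ is a finite disjoint union of closed discs containing these zeros. Just outside one of the discs, $\val\sigma(\zeta)=\delta(\zeta,\zeta_1)$ is slightly less than $\nu$. There \eqref{eq:factor}, the sentence following it and \eqref{eq:tau} give
\[\val\tau(\zeta)=l\val\sigma(\zeta)+\text{constant}.\]
As functions of the valuation of the distance to the centre of the disc, $\val\tau$ and $\val\sigma$ have slopes equal to the masses of their zeros in the disc. Summing over the discs proves the claim.

For a root in $W$ we have $\delta(\zeta',\zeta_1)=\delta_mr_1$, and this term occurs at least twice in \eqref{eq:factor}. So $\val u(\zeta)\ge\delta_mr_1-c_1r$. Together with Step 2 this gives $\val\Gamma\ge l\delta_mr_1\ge\delta_mr$.
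\end{proof}

\subsection{From a chart to a polynomial}

The function $\Gamma$ lives only on the chart. We pass to a polynomial in $Y$ by counting dimensions, in the spirit of Josefson's theorem on locally pluripolar sets \cite{Jos}.

\begin{proof}[Proof of Lemma \ref{lem:good}]
Take $\Gamma\in k\bbra{s^{1/Q}}$ as in Lemma \ref{lem:Gamma}, with $\delta_mQ\in\Z$. Let $I\subset k\bbra{s^{1/Q}}$ be the ideal generated by $\Gamma$ and the monomials of degree $\ge\delta_m$. Its colength is at most $c_3Q(\delta_mQ)^{d-1}$. Let $b$ be the least integer with $b^d>c_3\delta_m^{d-1}$. The polynomials in the $Y_a^{1/Q}$ of degree $<b$ in each $Y_a$ form a space of dimension $(bQ)^d$. So a nonzero one, $g$, lies in $I$, and
\[\ord g\le db=O(\delta_m^{1-1/d}).\]
Over a small compact neighbourhood $\Theta$ of $u^0$, the numbers $r$ and $\val s_1,\dots,\val s_d$ are bounded below by some $c_4>0$. So $\val\chi(g)\ge c_4\delta_m$ for $\chi\in\cD$ with $\val Y\in\Theta$. Since $\delta_m\to\infty$, we conclude by taking $m$ large and raising $g$ to a suitable power in $\Z[1/p]$.
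\end{proof}

\section{Existence of the limit}\label{sec:conv}

We prove Theorem \ref{thm:B}. Fix a module with nilpotent support and let $\omega$ be the filtration it defines on $A$. In this section $M$ and $M'$ denote direct sums of its subquotients, so that $\omega_M,\omega_{M'}\ge\omega$. We take $\kappa$ as in Proposition \ref{prop:torus} for both.

\subsection{A separating element}

Let $A^{(2)}=A\otimes_{\Fp[\ft]}A$ and $Z=\cM(A^{(2)})$. A point of $A^{(2)}$ is a pair $(\chi,\chi')$ of points of $A$ with the same $t$. Let $g$ and $N$ be as in Proposition \ref{prop:disc}, and let $E'$ be an open subgroup of $E^1$. Put
\[U=\{\val g\le N\}\subset Z,\qquad U'=\{(\chi,\chi')\in U:\chi'\in E'\chi\}.\]
On $U$ the section $t$ is nonzero and has simple zeros.

\begin{lem}\label{lem:clopen}
The set $U'$ is open and closed in $U$.
\end{lem}
\begin{proof}
For $X\in\fp$, the function $\val(\chi'(X)-\chi(uX))$ is continuous on $Z\times E^1$. So for each coset of $E'$, the locus where $\chi'=u\chi$ with $u$ in the coset is closed. In $U$ these finitely many loci are disjoint. By Lemma \ref{lem:fibres}(iii), it remains to prove that the locus where $f=w\overline w'$ has a zero of order $\ge3$ is closed in $U$.

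Give $z$ weight $1$, and let $\widetilde U$ be the compact set of points of $(k\otimes A^{(2)})[z^{1/p^\infty}]$ above $U$ at which the value $\zeta$ of $z$ satisfies $1\le\val\zeta\le q^2$. This interval meets every $\varphi^2$-orbit of zeros. Truncating the logarithms, $f$ is a uniform limit on $\widetilde U$ of elements of $W_L(k\otimes A^{(2)})[1/p]$. By Lemma \ref{lem:approx}, the functions $\val\theta_\zeta f$ and $\val\theta_{\zeta+\zeta^m}f$ are therefore continuous on $\widetilde U$.

If $f=(\varpi-[\zeta])^jf_1$, then $\val\theta_{\zeta+\zeta^m}f=j\delta_m\val\zeta+\val\theta_{\zeta+\zeta^m}f_1$. The last term tends to $\val\theta_\zeta f_1$ as $m\to\infty$. For $j=3$ it is bounded below by a constant $-c$, uniformly on $\widetilde U$, by (F1). So $f$ has order $\ge3$ at $\zeta$ if and only if
\[\val\theta_{\zeta+\zeta^m}f\ge3\delta_m\val\zeta-c\qquad\text{for all }m\in\mathbb M.\]
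This defines a compact subset of $\widetilde U$, whose image in $U$ is closed.
\end{proof}

\begin{prop}\label{prop:sep}
There is $\be\in A^{(2)}$ with $\val(\be-g1_{U'})\ge N-1$ at every point of $Z$.
\end{prop}
\begin{proof}
Filter $A^{(2)}[1/g]$ by the supremum of $\min_j(\omega(a_j)-jN)$ over all finite expressions $\sum a_jg^{-j}$ with $0\le j\in\Z[1/p]$. This is a perfect filtered ring with spectrum $U$. By Lemma \ref{lem:clopen} and (B2) it contains an $h$ with $\val(h-1_{U'})\ge N$ on $U$. By (B1) we can write $h=\sum a_jg^{-j}$ with $\omega(a_j)\ge jN-1$. Put $\be=\sum_{j\le1}a_jg^{1-j}$. The term $a_jg^{1-j}$ has valuation $\ge N-1$ on $U$ if $j>1$, and outside $U$ if $j\le1$. The claim follows.
\end{proof}

\subsection{Approximate representations}

Let $C_0$ be a completed algebraic closure of $\Frac\Fp\bbra T$ for the valuation $\val=\kappa\ord$. It contains $\Fp[\ft]$. We write $\omega$ also for the tensor product filtrations on
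\[C_0[\fp]=C_0\otimes_{\Fp[\ft]}A,\qquad C_0[\fp]\otimes_{C_0}C_0[\fp]=C_0\otimes_{\Fp[\ft]}A^{(2)}.\]

Fix $m\ge0$ and put $\Lambda_m=\Fp\bbra{T_m}$. The generic rank of $M$ over $\Lambda_m$ is $\rho=p^{md}\rk M$. Choose $\Lambda_m$-linear maps $\alpha:\Lambda_m^\rho\to M$ and $\beta:M\to\Lambda_m^\rho$ such that $\alpha\beta$ and $\beta\alpha$ are multiplication by the same nonzero $\varsigma\in\Lambda_m$. For $u\in\Lambda$, let $\mu(u)$ be the matrix with columns $\varsigma^{-1}\beta u\alpha(b_j)$, where $(b_j)$ is the standard basis. A superscript $(Q)$ on a matrix means that each entry is raised to the power $Q$. For $h=\sum c_X\ang X\in C_0[\fp]$ and large $n$, put
\[\nu_n(h)=\sum_Xc_X\,\mu(\exp p^nX)^{(1/p^n)}\in\mathrm M_\rho(C_0).\]

\begin{lem}\label{lem:nu}
Let $h,h'\in C_0[\fp]$ and $N>0$.
\begin{enumerate}[(i)]
\item $\nu_n(1)=1$ and $\nu_{n+1}(h)^{(p)}=\nu_n(h^p)$.
\item $\liminf_n\val\nu_n(h)\ge\omega(h)$.
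\item If $m$ is large in terms of $h,h',N$, then $\liminf_n\val\big(\nu_n(hh')-\nu_n(h)\nu_n(h')\big)\ge N$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is immediate. If $uM\subset\fm^sM$, then $uM\subset\fn^{\lfloor s/\kappa\rfloor}M$, so $\val\mu(u)\ge s-O(1)$. For $f\in A$ we have $\nu_n(f)^{(p^n)}=\mu(u)$ with $u\equiv f_n$ modulo $\fm^{p^{2n-O(1)}}$. This gives (ii) for $f$, and then for all $h$ by $C_0$-linearity.

For (iii), let $X,X'\in p^{-a}\fp_0$, and put $u=\exp p^nX$ and $u'=\exp p^nX'$. We have $\varsigma u'\alpha(b_j)=\sum_i\varsigma\mu(u')_{ij}\,\alpha(b_i)$. Apply $\beta u$, and use that $u$ commutes with $\Lambda_m$ modulo $\fm^{p^{n+m-a}}$. We get $\val(\mu(uu')-\mu(u)\mu(u'))\ge p^{n+m-a}-O(1)$. So the lower limit in (iii) is at least $p^{m-a}$ for $\ang X$ and $\ang{X'}$. The general case follows by bilinearity.
\end{proof}

Let $\fl$ be a lattice with $\fg_0\subset\fl\subset p^{-a}\fg_0$, and fix a basis $\mathcal B$ of it. For large $n$ the set $H_n=\exp(p^n\fl)$ is a uniform group, and we put
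\[a_n(M)=p^{-nd}\dim_{\Fp}M_{H_n}.\]
Let $\cR=\Fpbar\bbra{y_1^{1/Q},\dots,y_d^{1/Q}}\subset C_0$, where $Q$ is a power of $p$ large enough for all the elements under discussion. For a submodule $\cQ\subset\cR^\rho$ containing $(y_1,\dots,y_d)\cR^\rho$, put $\vol\cQ=Q^{-d}\dim\cR^\rho/\cQ$. This does not change when $Q$ is increased.

\begin{lem}\label{lem:vol}
If $\Psi\in\mathrm M_\rho(\cR)$ and $\Psi\cQ\subset\cQ'$, then $\vol\cQ'\le\vol\cQ+\ord\det\Psi$.
\end{lem}
\begin{proof}
Assume $\det\Psi\ne0$. After a linear change of variables, the restriction of $\det\Psi$ to the first axis has the same order as $\det\Psi$. Then the cokernel of $\Psi$ is generated by $Q\ord\det\Psi$ elements over $\Fpbar\bbra{y_2^{1/Q},\dots,y_d^{1/Q}}$. So the cokernel of $\Psi:\cR^\rho/\cQ\to\cR^\rho/\cQ'$ has dimension at most $Q^d\ord\det\Psi$.
\end{proof}

Put $\varsigma_n=\varsigma^{1/p^n}$. Let $\cQ_n$ be generated by $(y_1,\dots,y_d)\cR^\rho$ and the columns of the matrices $\varsigma_n\nu_n(\ang X-1)$, $X\in\mathcal B$.

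\begin{lem}\label{lem:coinv}
If $p^{m-a}\ge\kappa d$, then $\vol\cQ_n=p^{md}a_n(M)+o(1)$.
\end{lem}
\begin{proof}
For $X=X_\ft+X_\fp\in\mathcal B$ put $\gamma_X=\exp(p^nX_\ft)\exp(p^nX_\fp)$. For large $n$ these elements generate $H_n$, so $M_{H_n}=M/I$ with $I=\sum(\gamma_X-1)M$. As $T_m$ normalizes $H_n$, the subspace $I$ is a $\Lambda_m$-submodule. It contains $\mathfrak aM$, where $\mathfrak a=(y_1^{p^n},\dots,y_d^{p^n})\subset\Lambda_m$.

Let $J\subset\Lambda_m^\rho$ be generated by $\mathfrak a\Lambda_m^\rho$ and the $\beta(\gamma_X-1)\alpha(b_j)$. Then $\alpha(J)\subset I$. Since $\fm^{p^{n+m-a}}M\subset\fn^{dp^n}M\subset\mathfrak aM$, each $\gamma_X$ is $\Lambda_m$-linear modulo $\mathfrak aM$. Hence $\varsigma\beta(I)\subset J$. The resulting maps between $\Lambda_m^\rho/J$ and $M/I$ have cokernels killed by $\mathfrak a$ and $\varsigma^2$, with a bounded number of generators. So the two dimensions differ by $O(p^{n(d-1)})$. Finally $\cQ_n$ is the base change of $J$ along $x\mapsto x^{1/p^n}$, so $\vol\cQ_n=p^{(m-n)d}\dim\Lambda_m^\rho/J$.
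\end{proof}

\subsection{Comparison of two levels}

\begin{prop}\label{prop:compare}
Suppose that $M'=M$, or that $M$ and $M'$ are, in either order, $M_0$ and $M_1\oplus M_0/M_1$ for some $M_1\subset M_0$. Then for $0<\eps\le1/\kappa$ we have
\[a_{n'}(M')\le a_n(M)+\eps\rk M+o(1)\qquad\text{as }\min(n,n')\to\infty.\]
\end{prop}
\begin{proof}
\emph{Step 1. Choices.} Put $N=\kappa d+4$, and take $g$ from Proposition \ref{prop:disc}. In $C_0$ we have $\val g\le1$. Choose $E'$ so small that $\omega(\ang{uX_\fp}-\ang{X_\fp})\ge N$ for $u\in E'$ and $X\in\mathcal B$. Take $\be$ from Proposition \ref{prop:sep}. Checking on $U'$ and on its complement, (B1) gives
\begin{equation}\label{eq:central}
\omega\big((\ang X\otimes1-1\otimes\ang X)\,\be\big)\ge N-1\qquad(X\in\mathcal B).
\end{equation}

By Lemma \ref{lem:fibres}(ii), the $E'$-orbits cut $\cM(C_0[\fp])$ into finitely many disjoint closed sets. By (B2), choose $h_i\in C_0[\fp]$ which agree with their characteristic functions up to valuation $3$. All points of $C_0\otimes A^{(2)}$ lie over $U$. So (B1) shows that $\omega(h_i)\ge0$, and that each of
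\begin{equation}\label{eq:relations}
h_i^2-h_i,\quad h_ih_j\ (i\ne j),\quad1-\sum h_i,\quad h_i^p-h_i,\quad\be-g\sum h_i\otimes h_i
\end{equation}
has $\omega\ge3$.

Now choose $m$ so large that Lemma \ref{lem:coinv} applies, and that Lemma \ref{lem:nu}(iii) applies to the products $h_ih_j$ and to the finitely many products occurring in \eqref{eq:central}. Primes denote the objects attached to $M'$. The two modules have the same $\rho$, and we may use the same $\varsigma$ for both. In the second case of the proposition, choose the $\alpha(b_j)\in M_0$ so that the first ones form a generic basis of $M_1$, and use the induced generic bases of $M_1$ and $M_0/M_1$.

From now on only $n$ and $n'$ vary. We write $\equiv$ for congruence of matrices modulo valuation $\ge3-o(1)$.

\emph{Step 2. The ranks are stable.} By Lemma \ref{lem:nu} and \eqref{eq:relations}, the matrix $H=\nu_n(h_i)$ satisfies $\val H\ge-o(1)$ and $H^2\equiv H$. The iteration $H\mapsto3H^2-2H^3$ converges to an idempotent $\Pi_{i,n}\equiv\nu_n(h_i)$. Moreover
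\[\Pi_{i,n}\Pi_{j,n}\equiv0\quad(i\ne j),\qquad\sum_i\Pi_{i,n}\equiv1,\qquad\Pi_{i,n+1}^{(p)}\equiv\Pi_{i,n}.\]
Two idempotents whose difference has positive valuation have the same rank. So the rank of $\Pi_{i,n}$ is eventually constant. In the second case of the proposition, the matrices for $M_0$ are block triangular, with the matrices for $M_1$ and $M_0/M_1$ on the diagonal. So in both cases $\Pi_i=\Pi_{i,n}$ and $\Pi_i'=\Pi'_{i,n'}$ have the same rank for large $n,n'$.

\emph{Step 3. A matrix with small determinant valuation.} For $f=\sum h\otimes h'$ in $C_0\otimes A^{(2)}$ and $\Sigma\in\mathrm M_\rho(C_0)$, put
\[f*\Sigma=\sum\nu'_{n'}(h')\,\Sigma\,\nu_n(h).\]
By Lemma \ref{lem:nu}(ii), if $\omega(f)\ge s$ for a real $s$, then $\val(f*\Sigma)\ge\val\Sigma+s-o(1)$.

Subspaces of $C_0^\rho$ of equal dimension are isometric. Choose isometries $J_i$ from the image of $\Pi_i$ onto that of $\Pi_i'$. Put $\Sigma=\sum J_i\Pi_i$ and $\Sigma'=\sum J_i^{-1}\Pi_i'$. Both have valuation $\ge-o(1)$, and
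\[\Sigma'\Sigma\equiv1,\qquad\be*\Sigma\equiv g\sum\Pi_i'\Sigma\Pi_i\equiv g\Sigma.\]
As $\val g\le1$, it follows that $\val\det(\be*\Sigma)=\rho\val g+o(1)$.

Now $\det(\be*\Sigma)$ is a polynomial of degree $\rho$ in the entries of $\Sigma$. By what we have just shown, the least valuation of its coefficients is at most $\rho\val g+o(1)$. Since $\Fpbar$ is infinite, this least valuation is attained at some $\Sigma_0\in\mathrm M_\rho(\Fpbar)$. Put $\Psi=\be*\Sigma_0$ and $\eta=\varsigma_n\varsigma_{n'}$. Because $\be$ lies in $A^{(2)}$, we have
\begin{equation}\label{eq:det}
\eta\Psi\in\mathrm M_\rho(\cR),\qquad\ord\det(\eta^2\Psi)\le\rho\eps+o(1).
\end{equation}

\emph{Step 4. Conclusion.} For $X\in\mathcal B$, let $\Delta=\Psi\nu_n(\ang X)-\nu'_{n'}(\ang X)\Psi$. By \eqref{eq:central} and Lemma \ref{lem:nu}(iii), $\val\Delta\ge N-1-o(1)>\kappa d$. So the entries of $\eta^2\Delta$ lie in $\cR$ and have order greater than $d$. They therefore lie in $(y_1,\dots,y_d)$. The identity
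\[\eta^2\Psi\cdot\varsigma_n\nu_n(\ang X-1)=\varsigma_{n'}\nu'_{n'}(\ang X-1)\cdot\varsigma_n^2\eta\Psi+\varsigma_n\eta^2\Delta\]
shows that $\eta^2\Psi\,\cQ_n\subset\cQ'_{n'}$. Lemmas \ref{lem:vol} and \ref{lem:coinv} and \eqref{eq:det} give
\[p^{md}a_{n'}(M')\le p^{md}a_n(M)+\rho\eps+o(1).\]
Divide by $p^{md}$ and recall that $\rho=p^{md}\rk M$.
\end{proof}

\begin{thm}\label{thm:local}
Let $M$ have nilpotent support and let $\fl$ be any $\Zp$-lattice in $\fg$. Then
\[c_\fl(M)=\lim_np^{-nd}\dim_{\Fp}M_{\exp(p^n\fl)}\]
exists in $\mathbb R$. For every submodule $M_1$ we have $c_\fl(M)=c_\fl(M_1)+c_\fl(M/M_1)$.
\end{thm}
\begin{proof}
Shifting $n$, we may assume $\fl\supset\fg_0$. Since $\eps$ is arbitrary, the first case of Proposition \ref{prop:compare} shows that $(a_n(M))$ is a Cauchy sequence. The second case gives additivity.
\end{proof}

\begin{cor}\label{cor:banach}
Let $\Pi$ be an admissible Banach representation of $G$ over a finite extension of $\Qp$, whose locally analytic vectors have an infinitesimal character. Then Theorem \ref{thm:local} applies to the dual of the reduction of any $G$-stable unit ball of $\Pi$.
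\end{cor}
\begin{proof}
Let $P$ be the dual lattice. By \cite[Thm.~7.1]{ST}, $D(G)\otimes_{\Zp\bbra G}P$ is dual to the locally analytic vectors, so the components of $\Omega$ act on it by scalars. It has dense image in each $P_{\lambda,\ell}$. Hence Proposition \ref{prop:criterion} applies with $r=0$.
\end{proof}

\section{A bound for Sen operators}\label{sec:sen}

We prove that the Sen polynomial grows at most logarithmically towards the boundary of a deformation space. The method is that of Tate and Sen, as presented in \cite[\S3]{BC}, with constants that shrink as one goes up the cyclotomic tower (compare \cite{CC}). In this section $\val(p)=1$.

\subsection{Normalized traces}

Let $K/\Qp$ be a finite Galois extension, let $K_n=K(\mu_{p^n})$, and let $R_n:\widehat K_\infty\to K_n$ be Tate's normalized trace.

\begin{lem}\label{lem:traces}
Let $n_0$ be large and let $\gamma$ generate $\Gal(K_\infty/K_{n_0})$. There is $c_1\ge1$ such that for all $n>n_0$:
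\begin{enumerate}[(i)]
\item $\val R_nx\ge\val x-c_1p^{-n}$ on $\widehat K_\infty$;
\item $\val(\gamma-1)x\ge\val x+p^{-n}$ on $K_n$;
\item $\gamma-1$ is bijective on $\ker R_n$, and there $\val(\gamma-1)^{-1}x\ge\val x-c_1p^{-n}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F_n=\Qp(\mu_{p^n})$. The different of $K_n/F_n$ has valuation at most $c_0p^{-n}$ for a constant $c_0$ \cite[\S3.2]{Ta}. For large $n$ it multiplies $\cO_{K_\infty}$ into $\cO_{K_n}\otimes_{\cO_{F_n}}\cO_{F_\infty}$, on which $R_n$ is integral. This gives (i).

For an automorphism $\sigma$ of $K_n$ or $F_n$, let $i(\sigma)$ be the minimum of $\val(\sigma x-x)$ over the integers $x$ of that field. By \cite[IV, Props.~3, 4]{Ser}, each $\overline\sigma\in\Gal(F_n/\Qp)$ has a lift to $K_n$ with $i(\sigma)\ge i(\overline\sigma)-c_0p^{-n}$. So the subgroup $\{i>c_0p^{-n}\}$ of $\Gal(K_n/\Qp)$ has index bounded independently of $n$. It also meets $\Gal(K_n/F_n)$ trivially. For $n_0$ large it therefore contains $\gamma$, and $\gamma$ is the above lift of its restriction to $F_n$. Thus on $K_n$ the operator $\gamma-1$ raises valuations by at least
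\[\Big(\frac{p^{n_0+1}}{p-1}-c_0-2\Big)p^{-n}>\frac{p^{n_0-n}}{p-1}.\]
This gives (ii).

The space $\ker R_n$ is the completed sum of the $\gamma$-stable spaces $\xi_j^aK_j$, for $j\ge n$ and $0<a<p$, where $\xi_j$ is a primitive $p^{j+1}$-th root of unity. By (i), the projections $x\mapsto\xi_j^aR_j(\xi_j^{-a}x)$ lower valuations by $O(p^{-n})$. We have $\val(\gamma(\xi_j^a)/\xi_j^a-1)=p^{n_0-j}/(p-1)$. By the displayed inequality, $\gamma-1$ raises valuations on $\xi_j^aK_j$ by exactly this amount. This gives (iii).
\end{proof}

\subsection{The Sen polynomial}

Let $\cA$ be a commutative $\Qp$-Banach algebra, with its filtration denoted by $\val$. A continuous representation $\varrho:G_L\to\GL_2(\cA)$ has a Sen polynomial with coefficients in $\cA\otimes_{\Qp}L$. It is compatible with continuous change of $\cA$ and with restriction to open subgroups (\cite{Sen}, \cite[\S\S3--4]{DPS}). Let $\sigma(\varrho)$ be its discriminant.

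\begin{prop}\label{prop:sen}
Let $K\supset L$ be finite Galois over $\Qp$. There is a constant $c$, depending only on $K$, such that if $m\ge0$ and $\val(\varrho(g)-1)\ge p^{-m}$ for all $g\in G_K$, then $\val\sigma(\varrho)\ge-2m-c$.
\end{prop}
\begin{proof}
The first Tate--Sen axiom holds for $\cA\widehat\otimes\mathbb C_p$ with an arbitrarily small constant. So by \cite[Cor.~3.2.2]{BC} the cocycle $\varrho$ becomes trivial on $G_{K_\infty}$ after a change of basis congruent to $1$ modulo valuation $p^{-m}/2$. The matrix $U$ of $\gamma$ then has entries in $\cA\widehat\otimes\widehat K_\infty$, and $\val(U-1)\ge p^{-m}/2$.

Choose $n=m+O(1)$ with $n>n_0$ and $\eta:=c_1p^{-n}\le p^{-m}/10$. Write $U=1+U_1+U_2$ with $U_1=R_n(U-1)$. Then $\val U_1\ge4\eta$ and $\val U_2\ge b$, with $b=4\eta$. Put $V=-(\gamma-1)^{-1}U_2$, so that $\val V\ge b-\eta$. We get
\[(1+V)^{-1}U\,\gamma(1+V)=1+U_1+W,\qquad\val W\ge b+2\eta.\]
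So the new matrix satisfies the same estimates with $b+\eta$ in place of $b$. Iterating, we reach a basis in which $U$ has entries in $\cA\otimes K_n$ and $\val(U-1)\ge4\eta\ge p^{-n}$.

By Lemma \ref{lem:traces}(ii), $\gamma-1$ raises valuations by at least $p^{-n}$ on the $\cA\otimes K_n$-span of this basis. Hence $\log\gamma$ has valuation at least $\min_{i\ge1}(ip^{-n}-\val i)\ge-n$. The Sen operator is a fixed multiple of $\log\gamma$, and $\sigma(\varrho)$ is quadratic in its entries.
\end{proof}

\section{Global applications}\label{sec:global}

We prove Theorem \ref{thm:A}. From now on $L=F_v$ and $\mathsf D=D_v$, and $K_n$ is again a congruence subgroup.

\subsection{Completed cohomology}

The adelic centre acts on $\pi$ by a character determined by $\det\rbar$. Let $\widehat H$ be the completed cohomology of tame level $V^v$, with coefficients in $W(\F)$ and central character the Teichm\"uller lift of this character, localized at $\rbar$. It is taken in degree $1$ or $0$ according as $D$ is indefinite or definite. Let $P$ be its $W(\F)$-dual. Let $R$ be the universal deformation ring of $\rbar$ for a sufficiently large finite set of places, with universal deformation $\varrho$. We use the following standard facts (see \cite[\S4]{BDJ}, \cite{Em}, \cite[\S\S8.1, 8.5]{BHHMS} and \cite[\S9]{DPS}).
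\begin{enumerate}[(G1)]
\item The module $P$ is finite free over $\Zp\bbra G$.
\item The ring $R$ surjects onto the Hecke algebra acting on $P$. The space $(\widehat H/p)[\fm_R]$ is $\rbar\otimes\pi$ in the indefinite case and $\pi$ in the definite case.
\item Let $W=\vartheta\otimes\bigotimes_{\tau:L\to\Qpbar}\mathrm{Sym}^{2k_\tau}$, with $\vartheta$ a smooth irreducible representation of $G$. Then $\Hom_G(W,\widehat H\otimes\Qpbar)$ is finite dimensional and spanned by eigenvectors for $R$. At each of them, the two $\tau$-Hodge--Tate weights of $\varrho|_{G_L}$ differ by $2k_\tau+1$.
\end{enumerate}
These need no assumption on $p$, $V^v$ or $D_v$. For (G1), the torsion free group $G$ acts freely on the tower of quotients by the adelic centre, and localization at $\rbar$ kills $H^0$ and $H^2$ of a curve. Fact (G2) uses only the absolute irreducibility of $\rbar$, the Galois representations of Hilbert eigenforms and the Eichler--Shimura relation at good places. The space in (G3) consists of classical cusp forms, whose Hodge--Tate weights are given by \cite{Ski}.

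Write $R$ as a quotient of $W(\F)\bbra{x_1,\dots,x_r}$. Then $P$ is a module as in \S\ref{sec:criterion}, and $\pi^\vee$ is a quotient of $P/(p,x_1,\dots,x_r)P$.

\subsection{Nilpotence and a lower bound}

\begin{prop}\label{prop:nilp}
The module $\pi^\vee$ has nilpotent support.
\end{prop}
\begin{proof}
The discriminant $\sigma$ of the Sen polynomial of $\varrho|_{G_L}$ is an analytic function on the generic fibre of $\operatorname{Spf}R$, with coefficients in $L$. The ideal $\fm_R$ acts topologically nilpotently on each Banach completion of $D(G)\otimes_{\Zp\bbra G}P$ and on each $P_{\lambda,\ell}$. So $\sigma$ acts on all these spaces tensored with $L$, compatibly.

We first check that $\Omega+1=\sigma$ on $D(G)\otimes P\otimes L$, following \cite{DPS}. By (G1) the difference is given by a matrix over $D(G)\otimes L$. By (G3) this matrix vanishes in every representation $W$, because both terms act by $(2k_\tau+1)^2$ at the embedding $\tau$. The matrix coefficients of the $W$ span the locally algebraic functions for the adjoint group, which are dense in the locally analytic functions on $G$. So the matrix is zero. By density, $\Omega+1=\sigma$ on $P_{\lambda,\ell}\otimes L$ as well.

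Fix $j$ and let $n\ge j$ be large. Let $\cA$ be the closure of the image of $R[1/p]$ in the endomorphisms of $P_{p^n,p^j}$, filtered by $\val=p^{-n}\gain$. Then $\val(p)=1$ and $\val\ge p^{j-n}$ on $\fm_R$. Choose $K$ such that $\rbar$ is trivial on $G_K$. Proposition \ref{prop:sen} gives $\val\sigma\ge-2(n-j)-c$, with $c$ independent of $n$ and $j$. So Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{lem}\label{lem:lower}
There is $c>0$ with $\dim\pi^{G_{2n}}\ge c\,p^{2nd}$ for all $n$.
\end{lem}
\begin{proof}
The $G$-orbit of a nonzero element of $\Hom(\fg_0,\Zp)$ is a compact analytic manifold of dimension $2d$. So it has at least $c'p^{2nd}$ classes modulo $p^n$, for some $c'>0$. By \eqref{eq:unif} these classes form an orbit of characters of $G_n/G_{2n}$. By Clifford theory, $G/G_{2n}$ has an irreducible $\Qpbar$-representation $\vartheta$ of dimension at least $c'p^{2nd}$.

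Since $P\ne0$, the space $\Hom_G(\vartheta,\widehat H\otimes\Qpbar)$ is nonzero by (G1). Choose an eigenvector for $R$ in it. After a finite extension of coefficients, its image meets $\widehat H$ in a saturated lattice. The reduction of this lattice has dimension $\dim\vartheta$, is fixed by $G_{2n}$ and is killed by $\fm_R$. Now apply (G2).
\end{proof}

\subsection{The asymptotic formula}

\begin{thm}\label{thm:global}
Let $\mathfrak L$ be a $\Zp$-lattice in $D_v$. For every subquotient $\pi'$ of $\pi$, the limit
\[c_{\mathfrak L}(\pi')=\lim_np^{-nd}\dim_\F(\pi')^{1+p^n\mathfrak L}\]
exists and is finite. It is additive in short exact sequences of subquotients, and $c_{\mathfrak L}(\pi)>0$.
\end{thm}
\begin{proof}
For large $n$, the set $1+p^n\mathfrak L=\exp(p^n\mathfrak L)$ is a group. Let $\fl$ be the projection of $\mathfrak L$ to $\fg$ along the centre. Central pro-$p$ subgroups act trivially on $\pi$, so the invariants under $1+p^n\mathfrak L$ are those under $\exp(p^n\fl)$. Existence and additivity now follow from Proposition \ref{prop:nilp} and Theorem \ref{thm:local}. Since $\exp(p^n\fl)\subset G_{n-a}$ for a fixed $a$, Lemma \ref{lem:lower} shows that $c_{\mathfrak L}(\pi)>0$.
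\end{proof}

\end{document}
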